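\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\tr{\operatorname{tr}}
\def\vrad{\operatorname{vrad}}

\begin{document}

\title[Sections of isotropic bodies and regular ellipsoids]{On sections of isotropic convex bodies and regular ellipsoids without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52A23, 52A40}
\keywords{Convex body, section, centroid, isotropic position, covering number, $M$-ellipsoid}

\begin{abstract}
We give sharp estimates, in every dimension, for the volumes of sections and projections of an isotropic convex body that need not be symmetric. We deduce that Pisier's theorem on regular $M$-ellipsoids holds, with its full range of exponents, for all convex bodies with centroid at the origin. We also find the optimal dimension-free form of that theorem.
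\end{abstract}

\maketitle

\section{Introduction}

A convex body $K\subset\R^n$ is called {\it isotropic} if its centroid is the origin and $\int_K\langle x,u\rangle^2dx$ takes the same value for all $u\in S^{n-1}$. We call it {\it normalized} if, in addition, $\frac1{|K|}\int_K|x|^2dx=1$. Any convex body with centroid at the origin has a normalized isotropic linear image. By a theorem of Vaaler \cite{Va}, all central sections of the cube $[-\frac12,\frac12]^n$, whatever their dimension, have volume at least $1$.

One may ask whether isotropic bodies share this property up to a constant. That is, does
$$|K\cap F|_k\ge c^k$$
hold for every isotropic $K$ of volume $1$ and every $k$-dimensional subspace $F$? The sharp bound on the mean norm due to Bizeul \cite{Bi} gives this with $c/\sqrt{\log n}$ in place of $c$. We show that the logarithm is not needed, and that $K$ may even be replaced by $K\cap(-K)$. Throughout, $c,C,\dots$ are positive absolute constants, $K^*$ is the polar body of $K$, and $P_F$ is the orthogonal projection onto $F$.

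Our main motivation is a problem about covering numbers. Let $N(S,T)$ be the least number of translates of $T$ that cover $S$, and put
$$\mathcal N(K,t)=\max\big\{N(K,tB_2^n),\,N(B_2^n,tK),\,N(K^*,tB_2^n),\,N(B_2^n,tK^*)\big\}.$$
Pisier \cite{P} proved that, for each $0<\beta<2$, every {\it origin-symmetric} convex body has a linear image $K$ with
\begin{equation}\label{pisier}
\mathcal N(K,t)\le\exp\big(C_\beta\, n/t^\beta\big),\qquad t\ge1,
\end{equation}
where $C_\beta$ depends on $\beta$ only. The ball is then called a {\it regular $M$-ellipsoid} of $K$.

Without symmetry, and with a suitable choice of the origin, the case $t=1$ is due to V.~Milman and Pajor \cite{MP} and to Rudelson \cite{R}. Developing an approach of Klartag and V.~Milman \cite{KVM}, Vritsiou \cite{Vr} obtained (\ref{pisier}) for $\beta<2/5$. This left open the problem of whether the whole range $\beta<2$ is available for general convex bodies. The difficulty is that a single ellipsoid has to serve both $K-K$ and $K\cap(-K)$.

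Several related results are known. After the work of Bizeul and Klartag \cite{BK}, Bizeul \cite{Bi} found the optimal bounds for the mean norm and the mean width in isotropic position; see also \cite{BP}. By Sudakov's inequality, these give $\mathcal N(K,t)\le\exp(Cn\log n/t^2)$, which depends on the dimension and does not recover the case $t=1$ of (\ref{pisier}). For coverings of $K$ by balls, see E.~Milman \cite{EM} for the isotropic position, and Paouris and Pathak \cite{PP} for optimal estimates in a suitable position. To our knowledge, the range $\beta<2/5$ in (\ref{pisier}) has not been improved.

We solve the problem: every normalized isotropic convex body satisfies (\ref{pisier}) for all $\beta<2$ at once. In fact,
\begin{equation}\label{sharp}
\mathcal N(K,t)\le\exp\Big(\frac{Cn\log(2t)}{t^2}\Big),\qquad t\ge1,
\end{equation}
and for the cross-polytope no position does better.

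Our volume estimates are phrased in terms of Ball's bodies, which also appear in the work of Fradelizi, Meyer and Yaskin \cite{FMY}. They transfer a question about a non-symmetric body to Ball's body of a log-concave function on a subspace, and control the transfer by Berwald-type inequalities and the position of the centroid. Their function is the parallel section function of $K$. We also use a second function, built from the Laplace transform of $K$, which plays the same role for $K^*$. Its Ball body is estimated with the help of a recent inequality of Letwin \cite{Le}. This gives the bound for sections and (\ref{pisier}). The exact logarithm in (\ref{sharp}) needs a further tool, Eldan's stochastic localization.

Section 2 collects the lemmas. The estimates for sections and projections are proved in Section 3, and Section 4 contains the application to regular ellipsoids.

\section{Preliminary lemmas}

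For a $k$-dimensional convex body $S$, we write $\vrad(S)=(|S|/|B_2^k|)^{1/k}$. The support function of a bounded set $S\subset\R^n$ is $h_S$, and $w(S)=\E h_S(G)$ is its Gaussian width, $G$ being a standard Gaussian vector. We set $w(\emptyset)=0$.

We use the following classical inequalities; see \cite{AGM}. For a convex body $S\subset\R^k$:
\begin{itemize}
\item $\vrad(S-S)\le4\vrad(S)$ (Rogers--Shephard);
\item $\vrad(S)\vrad(S^*)\le1$ if the centroid of $S$ is $0$ (Blaschke--Santal\'o);
\item $\vrad(S)\vrad(S^*)\ge c$ if $S=-S$ (Bourgain--Milman).
\end{itemize}

Let $f:\R^k\to\R_+$ be log-concave and integrable, with $0$ in the interior of its support. Ball \cite{Ba} showed that
$$L_k(f)=\Big\{x\in\R^k:\ k\int_0^\infty t^{k-1}f(tx)\,dt\ge f(0)\Big\}$$
is a convex body. Polar coordinates give $|L_k(f)|=\int f/f(0)$. The first lemma records the Berwald-type comparisons that we need; compare \cite[Section 2]{FMY}.

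\begin{lemma}\label{ball}
Let $f$ be as above.

\noindent{\bf 1)} If $f^{1/m}$ is concave on the support of $f$, where $m\ge0$ is an integer, then the support is contained in $\binom{m+k}{k}^{1/k}L_k(f)$. For $m=0$ the assumption means that $f$ is constant on its support.

\noindent{\bf 2)} If $f(tx)\ge e^{-t}f(0)$ for all $t\ge0$, then $x\in(k!)^{-1/k}L_k(f)$.

\noindent{\bf 3)} If $f(0)=\max f$, then $f\ge e^{-k}f(0)$ on $\frac12L_k(f)$.
\end{lemma}

\noindent{\bf Proof.}
The function $I(x)=\frac{k}{f(0)}\int_0^\infty t^{k-1}f(tx)\,dt$ is homogeneous of degree $-k$. In case 1), a point $x$ of the support satisfies $f(tx)\ge(1-t)^mf(0)$ for $0\le t<1$, so $I(x)\ge\binom{m+k}{k}^{-1}$. In case 2), $I(x)\ge k!$.

For 3), let $x\in\frac12L_k(f)$ and write $f(x)=e^{-a}f(0)$. By log-concavity, $f(tx)\le e^{-at}f(0)$ for $t\ge1$. Hence $2^k\le I(x)\le1+k!/a^k$, and $a\le k$. \qed

\begin{lemma}\label{marginal}
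If $f$ is a log-concave probability density on $\R^k$ with barycenter $0$ and identity covariance, then $\vrad(L_k(f))\le2e\sqrt{2k}$.
\end{lemma}

\noindent{\bf Proof.}
By Markov's inequality, the integral of $f$ over $\sqrt{2k}B_2^k$ is at least $1/2$. Fradelizi's inequality \cite{F} states that $\max f\le e^kf(0)$ when the barycenter is $0$. Therefore
$$|L_k(f)|=1/f(0)\le2e^k(2k)^{k/2}|B_2^k|.\qed$$

The next statement is due to Letwin \cite{Le}. It is the only recent result on which our proofs depend.

\begin{lemma}\label{letwin}
There is an absolute constant $\kappa$ such that, for every log-concave random vector $Y$ in $\R^n$ with mean $0$ and identity covariance, and every symmetric matrix $U$,
$$\operatorname{Var}\langle UY,Y\rangle\le\kappa^2\|U\|_{HS}^2.$$
\end{lemma}

Put $H_Y(u)=\E\langle Y,u\rangle\,Y\otimes Y$. Since $\tr(H_Y(u)U)$ is the covariance of $\langle Y,u\rangle$ and $\langle UY,Y\rangle$, the Cauchy--Schwarz inequality gives
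\begin{equation}\label{third}
\|H_Y(u)\|_{HS}\le\kappa|u|,\qquad u\in\R^n.
\end{equation}

The following counterpart of Lemma \ref{marginal} will be used for the polar body. Estimating a volume through the Jacobian of the gradient of a Laplace transform is an idea of Klartag \cite{K}; see also \cite{KEM}.

\begin{lemma}\label{jacobian}
Let $\Psi$ be a smooth function on $\R^k$ with positive definite Hessian, such that $\Psi(0)=0$, $\nabla\Psi(0)=0$ and $\nabla^2\Psi(0)=I$. Suppose that, everywhere and for all $h\in\R^k$,
\begin{equation}\label{logdet}
\big|\partial_h\log\det\nabla^2\Psi\big|\le\kappa\sqrt k\,\langle\nabla^2\Psi\,h,h\rangle^{1/2}.
\end{equation}
Then $\vrad(L_k(e^{-\Psi}))\le8e^{\kappa/2}\sqrt k$.
\end{lemma}

\noindent{\bf Proof.}
Let $S=\frac12L_k(e^{-\Psi})$. By Lemma \ref{ball}, we have $0\le\Psi\le k$ on $S$. Fix $y\in\frac12S$ and put $\psi(t)=\Psi(ty)$. Then
$$\Big(\int_0^1\sqrt{\psi''(t)}\,dt\Big)^2\le\psi'(1)\le\psi(2)-\psi(1)\le k.$$
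Integrating (\ref{logdet}) along $[0,y]$, we get $\det\nabla^2\Psi\ge e^{-\kappa k}$ on $\frac12S$.

The centroid $z$ of $S$ need not be the origin, so we work on the set $S'=\frac14(z+S)\subset\frac12S$. If $y=\frac14(z+y_1)\in S'$ and $y_2\in S$, then
$$y+\tfrac14(y_2-z)=\tfrac14(y_1+y_2)\in S.$$
The convexity of $\Psi$ gives $\frac14\langle\nabla\Psi(y),y_2-z\rangle\le k$. Thus $\nabla\Psi(S')\subset4k(S-z)^*$. Since $\nabla\Psi$ is injective, a change of variables and the Blaschke--Santal\'o inequality yield
$$e^{-\kappa k}4^{-k}|S|\le|\nabla\Psi(S')|\le(4k)^k\frac{|B_2^k|^2}{|S|}.$$
Hence $\vrad(S)^2\le16e^\kappa k$. \qed

We next pass from volumes of projections to covering numbers. Results of this type go back to V.~Milman and Pisier \cite{MPi}.

\begin{lemma}\label{cover}
Let $0<\beta<2$, and let $S\subset\R^n$ be an origin-symmetric convex body with $\vrad(P_FS)\le(\dim F)^{-1/2}$ for every subspace $F\ne\{0\}$. Then
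$$\log N(S,rB_2^n)\le D_\beta\,n^{1-\beta/2}r^{-\beta},\qquad r>0,$$
where $D_\beta$ depends on $\beta$ only.
\end{lemma}

\noindent{\bf Proof.}
Pisier's theorem for the symmetric body $S$ gives an ellipsoid $\mathcal E$ and a constant $a=a(\beta)$ with
$$N(\mathcal E,S)\le e^{an},\qquad N(S,t\mathcal E)\le\exp(an/t^\beta).$$
After increasing $a$, the second bound holds for all $t>0$, because $N(\mathcal E,t\mathcal E)\le(3/t)^n$ for $t<1$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the semi-axes of $\mathcal E$, and let $l=\lfloor n/2\rfloor$. Denote by $F$ and $F'$ the spans of the first $l$ and the first $l+1$ axes. Then
$$\lambda_{l+1}\le\vrad(P_{F'}\mathcal E)\le e^{2a}\vrad(P_{F'}S)\le e^{2a}\sqrt{2/n}.$$
Since $P_{F^\perp}\mathcal E\subset\lambda_{l+1}B_2^n$, there is $a'=a'(\beta)$ such that
$$\log N(P_{F^\perp}S,rB_2^n)\le a'n^{1-\beta/2}r^{-\beta},\qquad r>0.$$

We now argue by induction on $n$. The body $P_FS$ is either $\{0\}$ or satisfies the hypothesis in $F$, and $S\subset P_FS+P_{F^\perp}S$. Cover the two summands by balls of radii $(1-\varepsilon)r$ and $\varepsilon r$. This gives
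$$\log N(S,rB_2^n)\le\big(D_\beta2^{\beta/2-1}(1-\varepsilon)^{-\beta}+a'\varepsilon^{-\beta}\big)n^{1-\beta/2}r^{-\beta}.$$
Choose $\varepsilon=\varepsilon(\beta)$ with $2^{\beta/2-1}(1-\varepsilon)^{-\beta}<1$, and then $D_\beta$ so large that the bracket is at most $D_\beta$. \qed

The last two lemmas are needed only for the sharp bound (\ref{sharp}). Comparisons between localization martingales and Gaussian vectors were introduced by Eldan and Lehec \cite{EL}; see also \cite{BK}. The version below allows some degenerate directions and is uniform in the point $x$. We denote by $W$ a standard Brownian motion in $\R^n$.

\begin{lemma}\label{martingale}
Let $M_t=\int_0^t\Gamma_s\,dW_s$, $0\le t\le\tau$, be a square integrable martingale in $\R^n$, and let $\sigma>0$. Suppose that, for each $s\le\tau$, the expected number of eigenvalues of $\Gamma_s\Gamma_s^{\top}$ smaller than $\sigma^2$ is at most $d$. Then, for every convex body $T$ containing $0$, every $x\in\R^n$ and every $r>0$,
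$$w\big(T\cap(x+rB_2^n)\big)\le\frac{\E h_T(M_\tau)}{\sigma\sqrt\tau}+r\sqrt d.$$
\end{lemma}

\noindent{\bf Proof.}
We may assume that the intersection is not empty. Let $\varphi$ be the support function of $(T-x)\cap rB_2^n$. It is convex and $r$-Lipschitz, and $\varphi(y)\le h_T(y)-\langle x,y\rangle$. The width to be estimated equals $\E\varphi(G)$.

Let $\Pi_s$ be the spectral projection of $\Gamma_s\Gamma_s^\top$ on $[0,\sigma^2)$. With an independent Brownian motion $W'$, put $R_t=\sigma\int_0^t\Pi_s\,dW'_s$. Then $\E|R_\tau|^2\le\sigma^2\tau d$. The quadratic variation of $M+R$ has density $\Gamma_s\Gamma_s^\top+\sigma^2\Pi_s\ge\sigma^2I$.

The function $u(t,y)=\E\varphi(y+\sigma\sqrt{\tau-t}\,G)$ is convex and Lipschitz in $y$, and $\partial_tu+\frac{\sigma^2}2\Delta u=0$ for $t<\tau$. By It\^o's formula, $u(t,M_t+R_t)$ is a submartingale. Therefore
$$\sigma\sqrt\tau\,\E\varphi(G)\le\E\varphi(M_\tau+R_\tau)\le\E h_T(M_\tau)-\langle x,\E M_\tau\rangle+r\sigma\sqrt{\tau d}.$$
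It remains to note that $\E M_\tau=0$. \qed

Let $D\subset\R^n$ be a convex body whose uniform probability measure has mean $0$ and identity covariance. Eldan's localization \cite{E} is the random probability density $\rho_t$ on $D$ proportional to $\exp(\langle\theta_t,x\rangle-\frac12\langle Q_tx,x\rangle)$, where
$$d\theta_t=A_t^{-1/2}dW_t+A_t^{-1}a_t\,dt,\qquad dQ_t=A_t^{-1}dt,\qquad\theta_0=0,\quad Q_0=0.$$
Here $a_t$ and $A_t$ are the barycenter and the covariance of $\rho_t$. It is shown in \cite{E} that the process is defined for all $t\ge0$, and that
\begin{equation}\label{sde}
da_t=A_t^{1/2}dW_t,\qquad dA_t=A_t^{1/2}H_Y(dW_t)A_t^{1/2}-A_t\,dt,
\end{equation}
where $Y=A_t^{-1/2}(X-a_t)$ and $X$ has density $\rho_t$. For positive powers of $A_t$, the next computation is Eldan's.

\begin{lemma}\label{moments}
Let $b=\max\{1+2\kappa^2,300\}$. For every integer $p\ge1$ and every $t\ge0$,
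$$\E\tr A_t^{\pm p}\le ne^{bp^2t},\qquad\E\tr Q_t^p\le nt^pe^{bp^2t}.$$
\end{lemma}

\noindent{\bf Proof.}
Let $q=\pm p$. Take an orthonormal eigenbasis of $A_t$, with eigenvalues $\lambda_i$, and put $H_{ijl}=\E Y_iY_jY_l$ in this basis. By (\ref{sde}) and It\^o's formula, the drift of $\tr A_t^q$ is
$$-q\tr A_t^q+\frac12\sum_{i,j,l}\gamma_{ij}H_{ijl}^2,\qquad\gamma_{ij}=q\,\lambda_i\lambda_j\frac{\lambda_i^{q-1}-\lambda_j^{q-1}}{\lambda_i-\lambda_j},$$
the quotient being understood as a derivative when $\lambda_i=\lambda_j$. We have
$$\gamma_{ij}=p\sum_{m=1}^{p-1}\lambda_i^m\lambda_j^{p-m}\quad(q=p),\qquad
\gamma_{ij}=p\sum_{m=0}^{p}\lambda_i^{-m}\lambda_j^{m-p}\quad(q=-p).$$
In both cases $\gamma_{ij}\le p(p+1)(\lambda_i^q+\lambda_j^q)$. By (\ref{third}), $\sum_{j,l}H_{ijl}^2\le\kappa^2$ for each $i$. So the drift is at most
$$\big(p+\kappa^2p(p+1)\big)\tr A_t^q\le bp^2\tr A_t^q.$$
Thus $e^{-bp^2t}\tr A_t^q$ is a nonnegative local supermartingale starting at $n$, which proves the first bound. The second follows by convexity, since $\tr(Q_t/t)^p\le\frac1t\int_0^t\tr A_s^{-p}\,ds$. \qed

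\section{Main results}

\begin{theorem}\label{main}
Let $K\subset\R^n$ be a normalized isotropic convex body, and let $T$ be either $K$ or $K^*$.\\
(1) For every subspace $F$ of dimension $k$, $1\le k\le n$,
$$\vrad(P_FT)\le C\sqrt{n/k}.$$
(2) For every $x\in\R^n$ and every $r\ge1$,
$$w\big(T\cap(x+rB_2^n)\big)\le C\sqrt{n\log(2r)}.$$
\end{theorem}

For $T=K$, part (1) is known (see \cite{KVM,EM}). We include its short proof because the proof for $T=K^*$ runs parallel to it.

\medskip
\noindent{\bf Proof.}
Put $D=\sqrt nK$, and let $X$ be uniformly distributed in $D$. Then $X$ has mean $0$ and identity covariance.

\noindent{\bf Part (1).}
The density of $P_FX$ is $f(y)=|D\cap(F^\perp+y)|_{n-k}/|D|$. By Brunn's theorem, it satisfies the hypothesis of Lemma \ref{ball}, 1) with $m=n-k$. Hence
$$P_FD\subset\binom nk^{1/k}L_k(f)\subset\frac{en}kL_k(f).$$
Lemma \ref{marginal} gives $\vrad(P_FD)\le Cn/\sqrt k$, which is the claim for $T=K$.

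For the polar body we maximize along the translates of $F^\perp$ instead of integrating. Let $\Lambda(\xi)=\log\E e^{\langle\xi,X\rangle}$, and define $g:F\to\R_+$ by
$$g=e^{-\Psi},\qquad\Psi(y)=\min_{\xi\in y+F^\perp}\Lambda(\xi).$$
The Hessian $A=\nabla^2\Lambda(\xi)$ is the covariance of the log-concave probability measure on $D$ with density proportional to $e^{\langle\xi,x\rangle}$. It is positive definite, and $\Lambda$ tends to infinity at infinity. So the minimum is attained at a single point $\xi(y)$, characterized by $\nabla\Lambda(\xi(y))\in F$. By the implicit function theorem $\xi(y)$ is smooth, and $\nabla\Psi(y)=\nabla\Lambda(\xi(y))$.

Let $h\in F$ and $\xi'=\partial_h\xi(y)$, and evaluate $A$ at $\xi(y)$. Then $P_F\xi'=h$ and $\nabla^2\Psi\,h=A\xi'\in F$. If $J:F\to\R^n$ is the inclusion, it follows that
$$(\nabla^2\Psi)^{-1}=J^\top A^{-1}J,\qquad\langle\nabla^2\Psi\,h,h\rangle=|A^{1/2}\xi'|^2.$$
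Since the centroid of $D$ is $0$, we have $\xi(0)=0$. Hence $\Psi(0)=0$, $\nabla\Psi(0)=0$ and $\nabla^2\Psi(0)=I$.

We now check (\ref{logdet}). Let $\widetilde X$ have density proportional to $e^{\langle\xi(y),x\rangle}$ on $D$, and put $Y=A^{-1/2}(\widetilde X-\E\widetilde X)$. The derivative of $A$ in the direction $\xi'$ is $A^{1/2}H_Y(A^{1/2}\xi')A^{1/2}$. Consequently,
$$\partial_h\log\det\nabla^2\Psi=\tr\big(\Pi\,H_Y(A^{1/2}\xi')\big),$$
where
$$\Pi=A^{-1/2}J(J^\top A^{-1}J)^{-1}J^\top A^{-1/2}$$
is the orthogonal projection onto $A^{-1/2}F$. As $\|\Pi\|_{HS}=\sqrt k$, inequality (\ref{logdet}) follows from (\ref{third}). Lemma \ref{jacobian} now gives $\vrad(L_k(g))\le C\sqrt k$.

Finally, if $y=P_F\xi$ with $\xi\in D^*$, then $\Psi(ty)\le\Lambda(t\xi)\le t$ for all $t\ge0$. By Lemma \ref{ball}, 2),
$$P_FD^*\subset(k!)^{-1/k}L_k(g)\subset\frac ekL_k(g).$$
Thus $\vrad(P_FD^*)\le C/\sqrt k$. Since $K^*=\sqrt nD^*$, this is the claim for $T=K^*$.

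\noindent{\bf Part (2).}
Consider the localization of $D$. Let $p=\lceil2\log(2r)\rceil$ and $\tau=1/(bp)$. For $t\le\tau$, Lemma \ref{moments} gives
$$\E\tr A_t^{\pm p}\le ne^p,\qquad\E\tr Q_t^p\le n(e/300)^p.$$
By Markov's inequality, each of the following numbers has expectation at most $ne^{-p}$:
\begin{itemize}
\item the number of eigenvalues of $A_t$ smaller than $1/9$;
\item the number of eigenvalues of $A_t$ larger than $9$;
\item the number of eigenvalues of $Q_t$ larger than $1/36$.
\end{itemize}
We apply Lemma \ref{martingale} with $\sigma^2=1/18$ and $d=2ne^{-p}$.

For $T=K^*$, take $M_t=a_t$. Here $\Gamma_t\Gamma_t^\top=A_t$, so the hypothesis of the lemma holds. Since $a_\tau\in\sqrt nK$, we have $h_T(M_\tau)\le\sqrt n$.

For $T=K$, take $M_t=\theta_t-Q_ta_t$. By (\ref{sde}),
$$dM_t=\Gamma_t\,dW_t,\qquad\Gamma_t=A_t^{-1/2}-Q_tA_t^{1/2}.$$
This martingale is square integrable, by Lemma \ref{moments} and the boundedness of $A_t$. Moreover,
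$$\Gamma_t\Gamma_t^\top=A_t^{-1}-2Q_t+Q_tA_tQ_t\ge A_t^{-1}-2Q_t.$$
On the intersection of the spectral subspaces where $A_t\le9$ and $Q_t\le1/36$, this quadratic form is at least $\frac19-\frac1{18}=\sigma^2$. By the min-max principle, the hypothesis of Lemma \ref{martingale} holds again.

To bound $h_T(M_\tau)$, let $y\in D$. The vector field $(z-y)\rho_\tau(z)$ has nonnegative flux through the boundary of $D$. Therefore
$$0\le\int_D\operatorname{div}\big((z-y)\rho_\tau(z)\big)\,dz=n+\langle M_\tau,a_\tau-y\rangle-\tr(Q_\tau A_\tau).$$
Taking the supremum over $y$, we obtain $h_D(M_\tau)\le n+\langle M_\tau,a_\tau\rangle$. On the other hand,
$$\E\langle M_\tau,a_\tau\rangle=\E\int_0^\tau\tr(I-Q_tA_t)\,dt\le n\tau\le n.$$
Hence $\E h_K(M_\tau)\le2\sqrt n$.

In both cases Lemma \ref{martingale} yields
$$w\big(T\cap(x+rB_2^n)\big)\le2\sqrt{18bnp}+re^{-p/2}\sqrt{2n}\le C\sqrt{n\log(2r)}.\qed$$

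By duality, part (1) answers the question about sections raised in the introduction.

\begin{corollary}\label{sections}
Let $K\subset\R^n$ be an isotropic convex body and let $F$ be a subspace of dimension $k\ge1$. If $K$ is normalized, then
$$\vrad\big(K\cap(-K)\cap F\big)\ge c\sqrt{k/n}.$$
If instead $|K|=1$, then $|K\cap(-K)\cap F|_k\ge c^k$.
\end{corollary}

\noindent{\bf Proof.}
The polar of $K\cap(-K)\cap F$ in $F$ is the convex hull of $P_FK^*$ and $-P_FK^*$. It is contained in $P_FK^*-P_FK^*$. The first inequality follows from part (1) of Theorem \ref{main} and the Rogers--Shephard and Bourgain--Milman inequalities.

If $|K|=1$, comparison with a ball of volume $1$ gives $\int_K|x|^2dx\ge cn$. The second inequality then follows by rescaling, since $|B_2^k|^{1/k}\ge c/\sqrt k$. \qed

\medskip
\noindent{\bf Remarks}

\noindent{\bf 1.}
Part (1) is sharp for all $k$ and $n$. If $K$ is the normalized cross-polytope, then $K$ is $\sqrt nB_1^n$ up to a bounded factor. The same is true of $K^*$ when $K$ is the normalized cube. For a coordinate subspace $F$, the volume radius of $P_F(\sqrt nB_1^n)$ is of order $\sqrt{n/k}$.

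\noindent{\bf 2.}
For $k=n$, the first inequality of Corollary \ref{sections} contains the slicing theorem of Klartag and Lehec \cite{KL}; see \cite{Br,KL2} for other recent proofs. For $x=0$ and $r=C\sqrt n$, the ball in part (2) contains $T$, and one recovers Bizeul's estimates \cite{Bi}.

\section{Application to regular ellipsoids}

Let $K\subset\R^n$ be a normalized isotropic convex body, and let $T$ be $K$ or $K^*$. The symmetric body $S=T-T$ contains $T$ and $-T$, so $S^*\subset T^*\cap(-T^*)$. The duality theorem of Artstein, V.~Milman and Szarek \cite{AMS} states that $\log N(B_2^n,tS^*)\le C\log N(S,ctB_2^n)$ for every origin-symmetric convex body $S$ and every $t>0$. Hence
\begin{equation}\label{duality}
\log N\big(B_2^n,t(T^*\cap(-T^*))\big)\le C\log N(T-T,ctB_2^n).
\end{equation}
It is therefore enough to cover $T-T$ by balls, for both choices of $T$.

The volume estimate alone solves the problem stated in the introduction. By part (1) of Theorem \ref{main} and the Rogers--Shephard inequality, the body $(T-T)/(4C\sqrt n)$ satisfies the hypothesis of Lemma \ref{cover}. So, for each $0<\beta<2$,
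$$\log N(T-T,tB_2^n)\le C_\beta\,n/t^\beta,\qquad t>0.$$
Together with (\ref{duality}), this proves (\ref{pisier}).

To reach the endpoint $\beta=2$ we use part (2). Sudakov's inequality \cite{AGM} says that $\log N(V,sB_2^n)\le Cw(V)^2/s^2$ for every bounded set $V$. Thus, for $s\ge1$ and all $x\in\R^n$,
$$\log N\big(T\cap(x+2sB_2^n),sB_2^n\big)\le\frac{Cn\log(4s)}{s^2}.$$
Let $t\ge1$. Start from a ball of radius $2^mt$ containing $T$, and halve the radius $m$ times. At each step, the part of $T$ lying in each ball is covered by the last inequality. This gives
$$\log N(T,tB_2^n)\le\sum_{j\ge0}\frac{Cn\log(2^{j+2}t)}{4^jt^2}\le\frac{C'n\log(2t)}{t^2}.$$

Now $N(T-T,2tB_2^n)\le N(T,tB_2^n)^2$. Combining this with (\ref{duality}), we get a bound of the same form for both sides of (\ref{duality}), as soon as $t$ exceeds an absolute constant $t_0$. For $1\le t\le t_0$, the additional factor is at most $N(t_0B_2^n,B_2^n)\le(3t_0)^n$, which only changes the constant. We have proved the following.

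\begin{theorem}\label{regular}
There is an absolute constant $C$ with the following property. If $K\subset\R^n$ is a normalized isotropic convex body and $T$ is $K$ or $K^*$, then for all $t\ge1$
$$\max\big\{N(T-T,tB_2^n),\ N\big(B_2^n,t(T\cap(-T))\big)\big\}\le\exp\Big(\frac{Cn\log(2t)}{t^2}\Big).$$
In particular, every convex body whose centroid or Santal\'o point is the origin has a linear image satisfying (\ref{sharp}), and hence (\ref{pisier}) for every $0<\beta<2$.
\end{theorem}

For the case of the Santal\'o point, apply the first assertion to the polar body, whose centroid is then the origin.

\medskip
\noindent{\bf Remark.}
The logarithm cannot be removed by changing the position, even for symmetric bodies. Let $\mathcal E$ be any ellipsoid with $N(\mathcal E,B_1^n)\le e^{an}$. In this remark the constants may depend on $a$.

By part (1) of Theorem \ref{main}, $\vrad(P_FB_1^n)\le C(\dim F)^{-1/2}$. As in the proof of Lemma \ref{cover}, there is a subspace $E$ of dimension at least $n/2$ with $P_E\mathcal E\subset Cn^{-1/2}B_2^n$. At least $n/3$ of the vectors $P_Ee_i$ have length at least $1/2$. By the restricted invertibility theorem \cite{BT}, there is a coordinate subspace of dimension $m\ge cn$ on which $|P_Ex|\ge c|x|$.

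Two points of this subspace lying in one translate of $t\mathcal E$ are thus at distance at most $Ct/\sqrt n$. Sch\"utt's estimate \cite{S} for the covering numbers of $B_1^m$ gives
$$\log N(B_1^n,t\mathcal E)\ge\log N\big(B_1^m,Ctn^{-1/2}B_2^m\big)\ge\frac{cn\log t}{t^2},\qquad C\le t\le c\sqrt n.$$

\end{document}
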